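\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\err}{\mathfrak e}
\newcommand{\ve}{\varepsilon}

\title[Hedgehog solutions: sharp regularity and decay]{Sharp global wellposedness and late-time tails of hedgehog solutions for the $(3+1)$ Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the hedgehog Skyrme equation is globally wellposed for data with a given modulus of continuity if and only if that modulus is square-Dini. Thus all H\"older data, of any size and possibly of infinite energy, give global solutions, while continuous data can blow up. For localized data of any size and degree we prove convergence to the Skyrmion with the $t^{-5}$ tail predicted by Bizo\'n, Chmaj and Rostworowski, and we show that this rate is attained generically.
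\end{abstract}
\maketitle

\section{Introduction}
The Skyrme model \cite{Sk} adds a quartic term to the Lagrangian of wave maps $U:\R^{3+1}\to SU(2)$, so that baryons can be described as topological solitons. Its hedgehog solutions have the form $U=\cos f-i\,r^{-1}x_j\sigma_j\sin f$, where $r=|x|$, $f=f(t,r)$ and the $\sigma_j$ are the Pauli matrices. Normalize the coupling constant to one and put
\[
w=w(r,f)=r^2+2\sin^2 f .
\]
The field equation is then
\begin{equation}\label{sk}
w(f_{tt}-f_{rr})-2rf_r+\sin(2f)\Bigl(1+f_t^2-f_r^2+\frac{\sin^2f}{r^2}\Bigr)=0,
\end{equation}
with boundary conditions
\begin{equation}\label{bc}
f(t,0)=n\pi,\qquad f(t,\infty)=0.
\end{equation}
The integer $n\ge0$ is the degree. The conserved energy is
\begin{equation}\label{en}
E=\int_0^\infty\Bigl(\frac w2(f_t^2+f_r^2)+\sin^2f+\frac{\sin^4f}{2r^2}\Bigr)dr .
\end{equation}

Write $f=\phi+rg$, where $\phi$ is a cut-off equal to $n\pi$ near $r=0$. Li \cite{Li} proved global wellposedness for all radial data $(g_0,g_1)\in H^k\times H^{k-1}(\R^5)$ with $k\ge4$. Recently Jeong \cite{Je} extended this to all data of finite energy, and proved that every such solution scatters to the static solution $Q$ of the same degree, the Skyrmion.

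We determine how rough the data can be, and how fast the convergence is. Since the degree makes sense for continuous maps, one might expect continuous data to give global solutions. This turns out to be false. A modulus of continuity $\omega$ guarantees global existence exactly when
\begin{equation}\label{dini}
\int_0^1\frac{\omega(r)^2}{r}\,dr<\infty .
\end{equation}
For all such data that decay at infinity, $f(t,r)-Q(r)$ is asymptotic to a multiple of $t^{-5}$. The coefficient is an explicit cubic integral of the radiation field, and it is nonzero on an open dense set of data. The precise statements are Theorems \ref{T1} and \ref{T2}.

\medskip\noindent\textbf{Main steps of the proof}

\medskip\noindent Step 1. A scale-invariant norm.

Li's transformation turns \eqref{sk} into a semilinear equation whose nonlinearity is $O(\Theta^2/r^2)$. We measure $\Theta$ by its $L^2$ averages along incoming light rays. The waves emitted from different dyadic distances to the origin are almost orthogonal in this norm, which explains the square in \eqref{dini}.

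\medskip\noindent Step 2. Non-blowup.

We split the solution into a small rough part and a part of finite energy. Their interaction in $r<\rho$ is assigned to the rough part. A weighted energy estimate controls the interaction in $r>\rho$ with a loss $\rho^{-1/4}$. The energy is subcritical near the origin, so this loss is affordable.

\medskip\noindent Step 3. Blowup when \eqref{dini} fails.

An incoming front shaped like $\omega$ emits waves of one sign at every scale as it focuses. They add up on a single outgoing light cone.

\medskip\noindent Step 4. A Liouville theorem.

A bounded solution that exists for all $t\in\R$ and has no incoming radiation is the Skyrmion. The same argument applies to the linearized equation. By compactness we obtain convergence to $Q$, uniformly on bounded sets of data, and then weighted decay estimates.

\medskip\noindent Step 5. The tail.

We compute the backscattering of the outgoing radiation explicitly. To change its coefficient, we send in a small wave from far away. The first order effect of this wave has a definite sign.

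\medskip\noindent\textbf{Connection with other works}.
\begin{enumerate}
\item Geba, Nakanishi and Rajeev \cite{GNR} treated small data in a critical Besov space. Geba and Grillakis \cite{GG} lowered Li's regularity to $s>7/2$, and Jeong \cite{Je} to $s>5/2$ and to the energy space. All these results require finite energy. The observation that the transformed equation reduces to the equivariant Yang--Mills equation near the origin, which we also use, appears in \cite{Je}.
\item Splitting the data into a rough and a regular part goes back to Bourgain \cite{Bo}. Dodson \cite{Do} combined this with a Morawetz correction of the energy to reach the critical regularity for the radial cubic wave equation. Step 2 is a variant of that idea.
\item We use the results of McLeod and Troy \cite{MT} on static solutions. Uniqueness in every degree, and the convexity behind it, are due to Jeong \cite{Je}. The linearized form of this convexity gives nondegeneracy in every degree. For $n=1$ this was proved with computer assistance in \cite{CDSS}. Rigidity of non-radiating solutions is the basis of the channel of energy method \cite{DKM,KLS}, which is used in \cite{Je}.
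\item Bizo\'n, Chmaj and Rostworowski \cite{BCR} observed the rate $t^{-5}$ numerically for $n=1$. They derived the coefficient $-\frac{64}{9}\int F^3$ by formal perturbation theory for small data with $n=0$. Luk and Oh \cite{LO} developed a general theory of tails in odd dimensions, in which the spatial profile is a zero-energy solution, as it is here. That theory assumes weak decay bounds and regularity of the solution, and we do not use it.
\end{enumerate}

\section{Reformulation and main results}
Following \cite{Li}, set
\[
\Theta=\int_{n\pi}^{f}w(r,y)^{1/2}\,dy .
\]
The map $(r,f)\mapsto(r,\Theta)$ is a homeomorphism of $[0,\infty)\times\R$. Equation \eqref{sk} becomes
\begin{equation}\label{th}
\Theta_{tt}-\Theta_{rr}+\frac2{r^2}\Theta=N(r,\Theta),\qquad N(r,\Theta)=\int_{n\pi}^fP(r,y)\,w(r,y)^{1/2}dy,
\end{equation}
where
\[
P(r,y)=a^2\bigl(3+(1+2a^2)^{-2}\bigr),\qquad a=\frac{\sin y}{r}.
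\]
Indeed, \eqref{sk} gives
\[
\Theta_{rr}-\Theta_{tt}=w^{-1/2}\sin(2f)(1+r^{-2}\sin^2f)+\int_{n\pi}^f2w^{-3/2}\sin^2y\,dy,
\]
and the $f$-derivative of the right side is $(2r^{-2}-P)w^{1/2}$. We usually omit the argument $r$ of $N$.

Put $u=t-r$ and $v=t+r$. The free waves for \eqref{th} are
\begin{equation}\label{free}
\Theta_H(t,r)=H(u)+H(v)-\frac1r\int_u^vH(x)\,dx,\qquad |\Theta_H|\le2\operatorname{osc}_{[u,v]}H .
\end{equation}
We call $H$ the \emph{profile} of the data $(\Theta_0,\Theta_1)=(\Theta_H,\partial_t\Theta_H)|_{t=0}$. Up to an affine function it is given by
\begin{equation}\label{prof}
2H(x)=\Theta_0(|x|)+\int_0^{|x|}\Theta_0\frac{ds}s+x\int_1^{|x|}\Theta_1\frac{ds}s .
\end{equation}
Source points are denoted by $(\tau,s)$, with $u'=\tau-s$ and $v'=\tau+s$. Kirchhoff's formula for the function $x_3r^{-2}\Theta$ on $\R^{3+1}$ gives the retarded solution operator
\begin{equation}\label{K}
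KG(t,r)=\frac14\iint_{u'<u<v'<v}\mu\,G\,du'dv',\qquad \mu=\frac{r^2+s^2-(t-\tau)^2}{2rs}\in[-1,1].
\end{equation}
The region of integration is $|r-s|<t-\tau<r+s$. Functions are extended by zero outside their domains. The Cauchy problem thus reads
\begin{equation}\label{duh}
\Theta=\Theta_H+K[N(\Theta)].
\end{equation}

Let $r_j=2^{-j}$ and $I_j=(r_j/2,r_j]$. For $L$ a power of two, let $\Delta_L=\{t,r\ge0,\ t+r\le L\}$. For functions on $\Delta_L$, and for all $j$ with $r_j\le L$, define
\[
\|\Theta\|_j=\sup_v\Bigl(\int_{I_j}|\Theta(v-s,s)|^2\frac{ds}s\Bigr)^{1/2},\qquad [G]_j=\sup_v\int_{I_j}|G(v-s,s)|\,s\,ds .
\]

\begin{defn}\label{def}
A \emph{solution} on $\Delta_L$ is a continuous function $\Theta$ that satisfies \eqref{duh} and $\sum_j\sup_{i\ge j}\|\Theta\|_i^2<\infty$. It is \emph{global} if it is a solution on every $\Delta_L$.
\end{defn}

The summability condition makes \eqref{duh} absolutely convergent. It holds whenever $|\Theta|\lesssim r^\gamma$ for some $\gamma>0$, so it holds for the solutions in \cite{Li,GG,Je}. A \emph{modulus} is a continuous, concave, increasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$.

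\begin{thm}[Sharp global wellposedness]\label{T1}
Let $\omega$ be a modulus.

\textup{(i)} Assume \eqref{dini}. Suppose that $|H(x)-H(y)|\le A_L\,\omega(|x-y|)$ on every interval $[-L,L]$. Then there is a unique global solution with profile $H$. If $H_k\to H$ locally uniformly with the same constants $A_L$, then the solutions converge locally uniformly. If $H\in C^\gamma_{loc}$ with $0<\gamma<1$, then $\Theta\in C^\gamma_{loc}$.

\textup{(ii)} Assume that \eqref{dini} fails. For all small $\ve>0$ there is no solution on $\Delta_2$ with profile $H(x)=\ve\,\omega((x-1)_+)$. More precisely, the evolution is continuous in $\Delta_2\cap\{t<1+r\}$, and $f\to-\infty$ at every point of the cone $t=1+r$, $0<r\le\frac12$.
\end{thm}

\begin{rem}
By \eqref{prof}, $H\in C^\gamma_{loc}$ whenever $\Theta_0\in C^\gamma_{loc}$, $\Theta_0(0)=0$, and $\Theta_1$ is the derivative of a $C^\gamma_{loc}$ function. Finite energy gives $\gamma=\frac12$. Any H\"older function $f_0$ with $f_0(0)=n\pi$ is allowed as data at rest, even a nowhere differentiable one.

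All radial data $(g_0,g_1)\in H^s\times H^{s-1}(\R^5)$ with $s>\frac32$ are allowed too. For $\frac32<s<2$, radial Sobolev inequalities \cite{CO} give $|\Theta_0'|+|\Theta_1|\lesssim r^{2s-4}$ near $r=0$, so $\gamma=2s-3$. For $s\le\frac32$, $f_0$ need not be continuous. We do not claim that $g$ stays in $H^s$ when $s\le\frac52$, nor uniqueness outside the class of Definition \ref{def}.
\end{rem}

We turn to the long-time behaviour. Let $Q$ be the Skyrmion of degree $n$, let $\Theta_Q$ be its transform, and put $P_Q(r)=P(r,Q(r))$. By Lemma \ref{nondeg} there is a unique $\zeta$ such that
\begin{equation}\label{zeta}
-\zeta''+\frac2{r^2}\zeta=P_Q\zeta,\qquad \zeta(0)=0,\qquad \lim_{r\to\infty}r^{-2}\zeta=1,
\end{equation}
and $\zeta>0$ for $r>0$. Set
\[
\Psi=\Theta-\Theta_Q=\int_Q^fw(r,y)^{1/2}dy .
\]
Fix $R_0\ge1$ and a modulus satisfying \eqref{dini}. Let $\cX$ be the Banach space of continuous profiles with finite norm
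\[
\|H\|_{\cX}=\sup_{|x|,|y|\le R_0}\frac{|H(x)-H(y)|}{\omega(|x-y|)}+\operatorname*{ess\,sup}_{|x|\ge R_0}\bigl(|x|^5|H(x)|+|x|^6|H'(x)|\bigr).
\]
For data as in Theorem \ref{T1}(i), the data of $\Psi$ have a profile in $\cX$ provided that $f_0(\infty)=0$ and, for some $\beta\in\R$,
\[
|\partial_r(f_0-\beta r^{-2})|+|f_1|\lesssim r^{-7}\qquad(r\ge R_0).
\]
This follows from \eqref{prof} and \eqref{Qinf}. It covers all data that agree with the vacuum or with the Skyrmion for large $r$.

\begin{thm}[Sharp relaxation to the Skyrmion]\label{T2}
Let $n\ge0$, and suppose that the data of $\Psi$ have profile $H\in\cX$. Then the radiation field $F(u)=\lim_{r\to\infty}rf(u+r,r)$ exists and is $O(\jp u^{-2})$. Put $M=\int_\R F^3du$. For $t-r\ge R_0+5$,
\begin{equation}\label{tail}
\Bigl|f(t,r)-Q(r)+\frac{64}9M\,\frac{\zeta(r)}{w(r,Q(r))^{1/2}}\,\frac t{(t^2-r^2)^3}\Bigr|\le\frac{C\jp r}{(t+r)^2(t-r)^4},
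\end{equation}
where $C$ is uniform on bounded subsets of $\cX$.

Moreover $M$ is continuous on $\cX$, and the set $\{M\ne0\}$ is open and dense. Density holds even under perturbations in $C_c^\infty$.
\end{thm}

Here $\jp x=(1+x^2)^{1/2}$. For generic data, $t^5(f(t,r)-Q(r))$ therefore has a nonzero limit at every $r>0$. When $M=0$ we obtain only the upper bound $O(t^{-6})$.

\section{Preliminary estimates}
We have $\partial_\Theta N=P\le4a^2$ and $\sin^2f\le\sqrt2|\Theta|$. Hence
\begin{equation}\label{N}
|N|\lesssim\frac{\Theta^2}{r^2},\qquad 0\le\partial_\Theta N\lesssim\frac{\min(1,|\Theta|)}{r^2},\qquad|\partial_\Theta^2N|\lesssim\frac{\min(1,|a|)}{r^2}.
\end{equation}
Let $S$ be the $2\sqrt2$-periodic function with $S(x)=\sqrt2x-x^2/2$ on $[0,2\sqrt2]$. Define
\[
N_0(r,x)=\frac3{r^2}\int_0^xS=\frac{2x-S(x)S'(x)}{r^2},\qquad N_1=N-N_0 .
\]
The nonlinearity $N_0$ is that of the Yang--Mills equation, extended periodically. We claim that
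\begin{equation}\label{N1}
|N_1(r,\Theta)|\lesssim\log(2+1/r)\,(1+|\Theta|).
\end{equation}
To see this, put $\Theta^0=\sqrt2\int_{n\pi}^f|\sin y|\,dy$. Then $S(\Theta^0)=\sin^2f$, and
\[
|\Theta-\Theta^0|\le\Bigl|\int_{n\pi}^fr^2w^{-1/2}dy\Bigr|\lesssim r^2\log(2+1/r)(1+|\Theta|).
\]
Since $P=3a^2+O(1)$, both $N(\Theta)$ and $N_0(\Theta)$ equal $N_0(\Theta^0)+O(|\Theta|+r^{-2}|\Theta-\Theta^0|)$. This proves \eqref{N1}.

Next we collect some properties of $K$. If $|G(\tau,s)|\le\bar G(s)$, then
\begin{equation}\label{K1}
|KG|\le\int_0^\infty\min(r,s)\,\bar G\,ds,\qquad|\nabla KG|\lesssim\int_0^\infty\bar G\,ds .
\end{equation}
Indeed, $\nabla KG$ consists of integrals of $G$ over the boundary of the region in \eqref{K}, and of $G\nabla\mu$ over its interior, and $|\nabla\mu|\le2/\min(r,s)$. When $\bar G\in L^1$, dominated convergence in this formula gives two more facts. If $G_k\to0$ pointwise with a common majorant, then $\nabla KG_k\to0$ pointwise. If $G$ is continuous away from $\tau=0$, then $\partial_tKG\to0$ as $r\to0$.

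For $G$ independent of time, $KG=\frac13\int\min(r,s)^2\max(r,s)^{-1}G\,ds$.

Finally, define
\[
h_G(u)=\frac14\iint_{|\tau-u|<s}\frac{s^2-(\tau-u)^2}s\,G\,d\tau ds .
\]
The identity
\begin{equation}\label{mu}
\mu=\frac{\tau-u}s+\frac{s^2-(\tau-u)^2}{2rs}
\end{equation}
gives
\begin{equation}\label{K2}
KG=h_G'(u)+\frac{h_G(u)}r-\frac12\int_r^\infty\!\!\int_{|t-\tau|<s-r}\mu\,G\,d\tau ds .
\end{equation}
In the last integral $1\le\mu\le s/r$. If $\bar G\lesssim\jp s^{-4}$, then $h_G$, $h_G'$ and $h_G''$ are bounded. In that case, for $r\ge1$, the last term of \eqref{K2} is $O(r^{-2})$ and its gradient is $O(r^{-3})$.

\begin{lem}\label{dy}
With absolute constants,
\begin{align}
|KG(t,r)|&\lesssim\sum_i\min(1,r/r_i)\,[G]_i,\label{dya}\\
\|KG\|_j&\lesssim\Bigl(\sum_{i\ge j}[G]_i^2\Bigr)^{1/2}+\sum_{i<j}2^{i-j}[G]_i .\label{dyb}
\end{align}
\end{lem}

\begin{proof}
Let $G_i=\one_{s\in I_i}G$. On the support of $G_i$, the variable $v'$ in \eqref{K} ranges over an interval of length at most $2\min(r,r_i)$. This proves \eqref{dya}. It also bounds the contribution of the indices $i\le j+1$ to \eqref{dyb}.

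For $i\ge j+2$ and $r\in I_j$, \eqref{K2} gives $KG_i=h_i'(u)+h_i(u)/r$, where $h_i=h_{G_i}$. We have
\[
|h_i|\lesssim r_i[G]_i,\qquad|h_i'|\lesssim[G]_i,\qquad\int_J|h_i''|\lesssim\frac{|J|}{r_i}[G]_i\quad\text{if }|J|\ge r_i .
\]
The last bound follows from
\[
2h_i''(u)=\int\bigl(G_i(u+s,s)+G_i(u-s,s)\bigr)ds-\iint_{|\tau-u|<s}s^{-1}G_i\,d\tau ds .
\]
The terms $h_i/r$ add up to $O(\sum_{i>j}2^{j-i}[G]_i)$, which is acceptable. When $v$ is fixed and $r\in I_j$, the variable $u$ runs over an interval $J$ of length $r_j$. For $k\ge i$, an integration by parts gives
\[
\Bigl|\int_Jh_i'h_k'\,du\Bigr|\lesssim r_j\,2^{i-k}[G]_i[G]_k .
\]
By Schur's test, $\int_J|\sum_ih_i'|^2\lesssim r_j\sum_i[G]_i^2$.
\end{proof}

An \emph{envelope} is a positive sequence $b\in\ell^2$ with $b_{j+1}\le b_j\le2^{1/4}b_{j+1}$. A nonzero, nonincreasing sequence $c\in\ell^2$ is dominated by the envelope $\max_{i\le j}2^{(i-j)/4}c_i$, which has comparable norm. If $b$ is an envelope and $[G]_j\le b_j\theta_j$ for all $j$, then Lemma \ref{dy} gives
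\begin{equation}\label{env}
\|KG\|_j\lesssim b_j\|\theta\|_{\ell^2},\qquad\|KG\|_{L^\infty}\lesssim\|b\|_{\ell^2}\|\theta\|_{\ell^2}.
\end{equation}

\section{Non-blowup for square-Dini data}
Fix $L$, and let $H$ be as in Theorem \ref{T1}(i). In this section constants depend only on $L$, $A_L$ and $\omega$. For $\ve>0$ the equation
\[
\Theta^\ve=\Theta_H+K[\one_{s>\ve}N(\Theta^\ve)]
\]
has a globally Lipschitz nonlinearity. Picard iteration gives a continuous solution on $\Delta_L$.

\begin{prop}\label{apriori}
There are an envelope $b$ and a number $\rho>0$, depending only on $L$, $A_L$ and $\omega$, such that $\|\Theta^\ve\|_j\lesssim b_j$ for all $j$ and all $\ve<\rho$.
\end{prop}

\begin{proof}
\emph{Splitting.} Let $\eta>0$ be a small absolute constant. Write $H=H^\flat+H^\sharp$, where $H^\flat$ is the piecewise affine interpolant of $H$ with mesh $\delta$. By \eqref{free}, $|\Theta_{H^\sharp}|\lesssim\min(\omega(r),\omega(\delta))$. By \eqref{dini} and dominated convergence, we can fix $\delta$ and an envelope $b$ such that
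\[
|\Theta_{H^\sharp}|\le b_j\ \text{ for }r\in I_j,\qquad\|b\|_{\ell^2}\le\eta .
\]
The radius $\rho=r_J\le\frac12$ will be chosen last. Implied constants do not depend on $\rho$ or $\ve$.

Write $\Theta=\Theta^\ve$. Let $Z$ solve the Lipschitz equation
\[
Z=\Theta_{H^\sharp}+Y,\qquad Y=K\bigl[\one_{\ve<s<\rho}N(\Theta)+\one_{s>\rho}N_0(Z)\bigr],
\]
and set
\[
W=\Theta-Z=\Theta_{H^\flat}+K\bigl[\one_{s>\rho}\bigl(N(\Theta)-N_0(Z)\bigr)\bigr].
\]
By \eqref{K1}, both $Y$ and $W$ are Lipschitz and vanish at $r=0$. We make the bootstrap assumptions, for $t\le T$,
\begin{equation}\label{boot}
\|Y\|_j\le b_j\ \text{ for all }j,\qquad|W|\le b_J(r/\rho)^{1/4}\ \text{ for }r\le\rho .
\end{equation}
Since $b_j\gtrsim r_j^{1/4}$, they hold at $T=0$ when $\rho$ is small, and the best constants in them are continuous in $T$. So it suffices to improve both by a factor $\frac12$.

\smallskip
\emph{The rough part.} By \eqref{boot}, $\|Z\|_j\le2b_j$ for all $j$, and $\|\Theta\|_j\le3b_j$ for $j\ge J$. Hence the source $G$ of $Y$ satisfies $[G]_j\le Cb_j^2$, with $C$ absolute. For small $\eta$, \eqref{env} gives $\|Y\|_j\le b_j/2$ and $|Z|\le2\eta$.

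\smallskip
\emph{A crude bound on $W$.} The function $W_{tt}-W_{rr}$ equals $-2W/r^2$ for $r<\rho$. For $r>\rho$ it equals
\[
r^{-2}\bigl(SS'(Z)-SS'(\Theta)\bigr)+N_1(\Theta).
\]
Apply d'Alembert's formula with the Dirichlet condition, which is \eqref{K} with $\mu$ replaced by $1$. Since $SS'$ is bounded, \eqref{boot} and \eqref{N1} give
\[
\|W(t)\|_\infty\lesssim\log(1/\rho)+\int_0^t\|W(\tau)\|_\infty\,d\tau .
\]
By Gronwall's inequality,
\begin{equation}\label{crude}
|W|\lesssim\log(1/\rho),\qquad\one_{r>\rho}|N_1(\Theta)|\lesssim\log^2(1/\rho).
\end{equation}

\smallskip
\emph{The weighted energy.} Put $\cU(r,W)=r^{-2}\bigl(\one_{r<\rho}W^2+\one_{r>\rho}S(W)^2/2\bigr)$. Then
\[
W_{tt}-W_{rr}+\partial_W\cU=\mathcal F:=\one_{r>\rho}\Bigl(N_1(\Theta)+\frac3{r^2}\int_0^Z\bigl(S(W+x)-S(x)\bigr)dx\Bigr).
\]
By periodicity, $|S(W+x)-S(x)|\le\sqrt2\operatorname{dist}(W,2\sqrt2\,\mathbb Z)\le2S(W)$. Therefore
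\[
|\mathcal F|\le\one_{r>\rho}\bigl(|N_1(\Theta)|+12\eta\,r^{-2}S(W)\bigr).
\]
Let $W_\pm=W_t\pm W_r$, $\lambda=(1+r/\rho)^{1/8}$ and $m=\lambda-\lambda^{-1}$. Define
\[
e=\frac\lambda2W_+^2+\frac1{2\lambda}W_-^2+(\lambda+\lambda^{-1})\,\cU,\qquad\mathfrak f=\frac\lambda2W_+^2-\frac1{2\lambda}W_-^2-m\,\cU .
\]
Multiplying the equation by $\lambda W_++\lambda^{-1}W_-$, we obtain
\begin{equation}\label{mult}
\partial_te-\partial_r\mathfrak f=-\frac{\lambda'}2\bigl(W_+^2+\lambda^{-2}W_-^2\bigr)+(m\,\cU)_r+\bigl(\lambda W_++\lambda^{-1}W_-\bigr)\mathcal F .
\end{equation}
Here $(m\,\cU)_r$ is the derivative at fixed $W$. The identity is justified by smoothing the data and the source, since $W$ is a finite energy solution of a linear wave equation with bounded source.

The function $m$ is concave and $m(0)=0$, so $rm'\le m$. Also $r^2\cU$ jumps downward at $r=\rho$, because $S(W)^2\le2W^2$. Hence $(m\,\cU)_r\le-m\,\cU/r$. For $r>\rho$ we have $r\lambda'\ge c\lambda$ and $m\ge c\lambda$, with $c>0$ absolute. If $\eta$ is small, the negative terms in \eqref{mult} therefore absorb the term containing $\eta$. The right side of \eqref{mult} is then at most $C\one_{r>\rho}\,r\lambda N_1(\Theta)^2$.

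The flux $\mathfrak f$ vanishes at $r=0$, and $e\ge\mathfrak f$. Integrating over $\Delta_L$ up to time $t$ and using \eqref{crude}, we get
\[
\int_0^{L-t}e\,dr\lesssim\rho^{-1/8}\log^4(1/\rho)\lesssim\rho^{-1/4}.
\]
For $r\le\rho$ it follows that $|W|\lesssim r^{1/2}\rho^{-1/8}\le\rho^{3/8}(r/\rho)^{1/4}$. Since $b_J\gtrsim\rho^{1/4}$, this improves \eqref{boot} when $\rho$ is small.

We now fix $\rho$. The proposition follows from \eqref{boot} and \eqref{crude}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}\textup{(i)}]
We have $[N(\Theta^\ve)]_j\lesssim b_j^2$. By \eqref{dya}, the sources in $s<r_k$ contribute $O(\sum_{j\ge k}b_j^2)$ to $\Theta^\ve$. By \eqref{K1} and \eqref{env}, the other sources contribute a function whose Lipschitz constant depends only on $k$. So the family $\Theta^\ve$ is precompact in $C(\Delta_L)$, and any limit as $\ve\to0$ is a solution.

For uniqueness, let $\Theta$ and $\tilde\Theta$ be two solutions that agree for $t\le t_0$. Choose an envelope $b$ that dominates both. Let $\chi=\one_{t_0\le t\le t_0+d}$ and $X=\sup_j\|\chi(\Theta-\tilde\Theta)\|_j/b_j$. By \eqref{N},
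\[
[\chi(N(\Theta)-N(\tilde\Theta))]_j\lesssim Xb_j\theta_j,\qquad\theta_j=\min\bigl(b_j,(d/r_j)^{1/2}\bigr).
\]
By \eqref{env}, $X\lesssim\|\theta\|_{\ell^2}X$. Since $\|\theta\|_{\ell^2}\to0$ as $d\to0$, we get $X=0$ for some $d$ independent of $t_0$. This proves uniqueness. The compactness above is uniform in $H$, so continuous dependence follows as well.

Suppose finally that $\omega(r)=r^\gamma$. Then $b_j\lesssim r_j^{\kappa}$ with $\kappa=\min(\gamma,\frac14)$. By \eqref{dya}, a bound $\|\Theta\|_j\lesssim r_j^\kappa$ improves to $|\Theta|\lesssim r^{\min(2\kappa,\gamma)}$. After finitely many steps, $|\Theta|\lesssim r^\gamma$. By \eqref{K1}, $K[\one_{s<d}N]=O(d^{2\gamma})$, and $K[\one_{s>d}N]$ has Lipschitz constant $O(d^{\gamma-1})$. Hence $\Theta\in C^\gamma$.
\end{proof}

\section{Blowup beyond the square-Dini threshold}
\begin{proof}[Proof of Theorem \ref{T1}\textup{(ii)}]
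By uniqueness, any solution vanishes on $\Delta_1$. Translate time by $1$, so that the data are given at $t=-1$. Then $\Theta=0$ for $v\le0$. In the region $u<0<v\le1$ we have
\[
\Theta_H=\ve\omega(v)-\frac{h(v)}r,\qquad h(v)=\ve\int_0^v\omega\ \ge\ \frac\ve2\,v\,\omega(v),\qquad|\Theta_H|\le\ve\omega(v).
\]
The sources that affect a point of this region satisfy $s\ge|u|/2$. So \eqref{duh} is a Lipschitz Volterra equation on each set $u\le-\delta$, and it has a unique continuous solution for $u<0$.

Let $\Lambda(u,v)=1+(v/|u|)^{1/4}$ and $\sigma=v'+|u|$. Then
\begin{equation}\label{Lam}
\int_{u'<u}\Lambda(u',v')^3s^{-2}du'\lesssim\frac1\sigma,\qquad\int_0^v\frac{dv'}\sigma\lesssim\Lambda(u,v).
\end{equation}
Since $\omega$ is increasing, \eqref{N} and \eqref{Lam} show that the Picard iteration preserves the bound $|\Theta|\le2\ve\omega(v)\Lambda$ when $\ve$ is small. They also give $|\Theta-\Theta_H|\lesssim\ve^2\omega(v)^2\Lambda$.

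Put $q(x)=x|x|$. Since $S(x)=\sqrt2|x|+O(x^2)$, at a source point we have
\[
N(\Theta)=\frac{3\,q(\Theta_H)}{\sqrt2\,s^2}+O\bigl(\ve^3\omega(v')^3\Lambda^3s^{-2}\bigr)+O\bigl(\Lambda\log(2+1/s)\bigr).
\]
Let $|u|\le v$, and set $I=\int_{|u|}^v\omega(x)^2\,dx/x$. By \eqref{Lam}, the two error terms contribute $O(1+\ve^3I)$ to $\Theta$.

In the main term, \eqref{mu} gives $\mu=\sigma/s-1+O(\sigma/r)$, and $s$ runs from $\sigma/2$ to $1+v'$. Dropping the term $O(\sigma/r)$ and extending the range of $s$ to infinity each cost $O(1)$. After the substitution $x=\sigma/s$, we get
\[
\Theta=\frac3{2\sqrt2}\int_0^v\frac{dv'}\sigma\int_0^2(x-1)\,q\Bigl(\ve\omega(v')-\frac{h(v')}\sigma x\Bigr)dx+O(1+\ve^3I).
\]
Pair the points $1\pm x$, and use $q(y)-q(z)\ge(y-z)^2/2$ for $y\ge z$. This shows that the inner integral is at most $-h(v')^2/(2\sigma^2)$. For $v'\ge|u|$ this is at most $-\ve^2\omega(v')^2/32$. So for small $\ve$,
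\[
\Theta\le C-c\,\ve^2I .
\]
If \eqref{dini} fails, then $I\to\infty$ as $u\uparrow0$ with $v$ bounded away from zero.
\end{proof}

\section{The Skyrmion and a Liouville theorem}
We quote the following from \cite[Theorems 2.3--2.5, Lemmas 6.3 and 6.4]{MT}; see also \cite[Lemma 2.1]{Je}. For each $n\ge0$, \eqref{sk}--\eqref{bc} has a static solution $Q$ of finite energy. For $n=0$ the only one is $Q=0$. For $n\ge1$, every such solution satisfies
\begin{equation}\label{MT}
Q'<0,\qquad wQ'^2>2\sin^2Q+r^{-2}\sin^4Q .
\end{equation}
Moreover there are $\alpha_0,\alpha>0$ such that $Q'=-\alpha_0+O(r^2)$ as $r\to0$, while $r^2Q\to\alpha$ and $r^3Q'\to-2\alpha$ as $r\to\infty$. We put $\alpha=0$ if $n=0$.

At infinity the static equation reads $r^2Q''+2rQ'-2Q=O(r^{-6})$. Hence
\begin{equation}\label{Qinf}
Q=\alpha r^{-2}+O(r^{-6}),\qquad Q'=-2\alpha r^{-3}+O(r^{-7}),\qquad P_Q\lesssim\jp r^{-6}.
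\end{equation}

\begin{lem}\label{nondeg}
The static solution $Q$ is unique \textup{(\cite{Je})}. Problem \eqref{zeta} has a unique solution. It satisfies $0<\zeta\lesssim r^2$ and $\zeta=r^2+K[P_Q\zeta]$.
\end{lem}

\begin{proof}
We may assume $n\ge1$. Take $y=Q$ as the independent variable and put $z=-dr/dy$. The static Lagrangian becomes
\[
\ell(y,r,z)=\frac{r^2+2\sin^2y}{2z}+\Bigl(\sin^2y+\frac{\sin^4y}{2r^2}\Bigr)z,
\]
and the equation is $\frac d{dy}\ell_z=-\ell_r$. With $a=\sin y/r$ and $q=1/z$, we have
\[
\ell_{zz}=r^2(1+2a^2)q^3,\qquad\ell_{rz}=-r(q^2+a^4),\qquad\ell_{rr}=(q^2+3a^4)/q .
\]
The Hessian determinant is $r^2a^2(2q^4+a^2q^2+6a^4q^2-a^6)$. So for $\sin y\ne0$ the Hessian is positive definite on the convex set $\{z|\sin y|\le\sqrt2\,r\}$. By \eqref{MT}, every static solution lies in this set.

For two solutions, the product of the difference of $r$ and the difference of $\ell_z$ is therefore monotone in $y$. It tends to zero at both ends, so it vanishes identically and the solutions coincide. This is Jeong's convexity argument.

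Since $rP_Q\in L^1$, solutions of the differential equation in \eqref{zeta} behave like $r^2$ or $r^{-1}$ at each end, with the corresponding behaviour of the derivative. Let $\zeta\not\equiv0$ be one that behaves like $r^2$ at the origin. Then $\xi=\zeta/(w^{1/2}|Q'|)$ is a Jacobi field of $\ell$. Hence
\[
\mathcal J=\xi\bigl(\ell_{rz}\xi-\ell_{zz}\xi_y\bigr)=-r(q^2+a^4)\xi^2+r^2(1+2a^2)q^2\xi\xi_r
\]
satisfies $d\mathcal J/dy=-\operatorname{Hess}\ell\,(\xi,-\xi_y)$, which is negative almost everywhere. Also $\mathcal J\to0$ as $r\to0$. So $\mathcal J$ cannot vanish at any $r>0$, and it cannot tend to zero at infinity.

The first fact shows that $\zeta$ has no zero. If $\zeta$ behaved like $r^{-1}$ at infinity, then $\xi=O(r)$ and $\xi_r=O(1)$, so $\mathcal J=O(r^{-3})$. This is excluded by the second fact. Thus $\zeta$ grows like $r^2$ and can be normalized. Finally, $\zeta-K[P_Q\zeta]$ is a static free wave that vanishes at $r=0$, so it equals $r^2$.
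\end{proof}

The function $\Psi$ solves \eqref{th} with $N$ replaced by
\[
\cN(r,\psi)=N(r,\Theta_Q+\psi)-N(r,\Theta_Q).
\]
We have $|f-Q|\le|\psi|/r$ and $\Theta_Q=O(r^2)$. Thus \eqref{N} and \eqref{Qinf} give
\begin{equation}\label{cN}
\begin{aligned}
&\cN_\psi\lesssim1+|\psi|r^{-2},&&|\cN_{\psi\psi}|\lesssim r^{-2}&&(r\le1),\\
&\cN_\psi\lesssim\min(r^{-2},\,r^{-6}+\psi^2r^{-4}),&&|\cN_{\psi\psi}|\lesssim r^{-5}+|\psi|r^{-4}&&(r\ge1).
\end{aligned}
\end{equation}
In particular, if $|\psi|\lesssim\min(r,1)$, then
\begin{equation}\label{p0}
\cN_\psi\lesssim p_0(r):=r^{-1}\jp r^{-3},\qquad|\cN|\lesssim\jp r^{-4}.
\end{equation}
For $r\ge1$ and $|\psi|\lesssim1$ we have $f=\psi r^{-1}+\alpha r^{-2}+O(r^{-5})$, and so
\begin{equation}\label{expN}
\cN_\psi=4\psi^2r^{-4}+8\alpha\psi r^{-5}+O(r^{-6}).
\end{equation}
We also record that
\begin{equation}\label{fr}
w^{1/2}f_t=\Psi_t,\qquad w^{1/2}f_r=\Psi_r+w(r,Q)^{1/2}Q'-\int_Q^frw^{-1/2}dy .
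\end{equation}

\begin{prop}[Liouville theorem]\label{liou}
Let $\mathcal M(r,\psi)$ be either $\cN(r,\psi)$ or $P_Q(r)\psi$. Let $D$ be continuous on $\R\times[0,\infty)$, with $|D|\lesssim\min(r,1)$ and $D=K[\mathcal M(D)]$. Then $D=0$.
\end{prop}

\begin{proof}
In both cases $\mathcal M$ obeys \eqref{p0}. So $D$ has bounded gradient, and $h=h_{\mathcal M(D)}$ is bounded.

Suppose first that $h$ is constant. For $\sigma\in\R$ let $m(r)=r\sup_t|D(t+\sigma,r)-D(t,r)|$. By \eqref{K2},
\[
m(r)\lesssim\int_r^\infty s\,p_0(s)\,m(s)\,ds .
\]
The integral converges because $m\lesssim r$. Gronwall's inequality gives $m=0$, so $D$ is static. In the linear case $D$ is then a bounded multiple of $\zeta$, hence zero. In the nonlinear case, \eqref{K2} gives $D=O(r^{-1})$ and $D'=O(r^{-2})$ at infinity. By \eqref{fr}, the corresponding $f$ is a static solution of \eqref{sk}--\eqref{bc} with finite energy. So $D=0$ by Lemma \ref{nondeg}.

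In general, define
\[
\mathcal E(u)=\int_0^\infty\Bigl(\frac12(D_t+D_r)^2+\frac{D^2}{r^2}-\int_0^D\mathcal M\,d\psi\Bigr)(u+r,r)\,dr .
\]
By \eqref{K2}, the integrand is $O(\jp r^{-2})$, and $D_tD_r\to-h''(u)^2$ as $r\to\infty$. Also $D_tD_r\to0$ as $r\to0$. The energy identity therefore gives
\begin{equation}\label{flux}
\mathcal E(u_1)-\mathcal E(u_2)=\int_{u_1}^{u_2}h''(u)^2du .
\end{equation}
Since $\mathcal E$ is bounded, $h''\in L^2(\R)$.

Let $t_k\to\pm\infty$. A subsequence of the translates $D(\cdot+t_k,\cdot)$ converges locally uniformly to a function that satisfies the same hypotheses. The function $h$ of this limit is the limit of $h(\cdot+t_k)$. It is affine and bounded, hence constant. By the first case the limit is zero. The gradients of the translates then tend to zero pointwise, so $\mathcal E(t_k)\to0$ along the subsequence.

Now \eqref{flux} gives $h''=0$. Thus $h$ is constant, and $D=0$.
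\end{proof}

\section{Uniform bounds and convergence to the Skyrmion}
From now on $H$ denotes the profile of the data of $\Psi$, so that
\[
\Psi=\Theta_H+K[\cN(\Psi)].
\]
We let $H$ range over a bounded set $\mathcal B\subset\cX$ that contains $0$. All constants are uniform over $\mathcal B$. Put $u_0=R_0+5$. By \eqref{free},
\begin{equation}\label{freedec}
|\Theta_H|\lesssim1,\qquad\text{and}\qquad|\Theta_H|\lesssim rv^{-1}u^{-5}\ \text{ for }u\ge R_0 .
\end{equation}

\begin{prop}\label{unif}
We have $|\Psi|\lesssim1$ for $t\ge0$, and $|\Psi|\lesssim\min(r,1)$ for $v\ge u_0$. Moreover $\Psi(t,r)\to0$ as $t\to\infty$, uniformly for bounded $r$ and $H\in\mathcal B$.
\end{prop}

\begin{proof}
\emph{The rough part leaves the origin.} We work on $\Delta_L$, with constants depending on $L$. The profile of $\Theta$ is Lipschitz on $[R_0,L]$, and $\|\Theta\|_j\lesssim b_j$ by Proposition \ref{apriori}. Put
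\[
c_j(x)=\sup_{i\ge j}\|\one_{v\ge x}\Theta\|_i,\qquad\beta_j=\Bigl(\sum_{i\ge j}b_i^2\Bigr)^{1/2}.
\]
Points with $v\ge x$ and $r\le r_j$ only see sources with $v'\ge x-2r_j$. So if $x-R_0\ge4r_j$, \eqref{dyb} gives
\[
c_j(x)\lesssim r_j+\sum_{i\le j}2^{i-j}\beta_i\,c_i(x-2r_j).
\]
For $\Lambda\ge1$ and $R_0\le x\le L$, let $m_j(x)=\min((x-R_0)/r_j,\Lambda)^{1/2}$. Then $X=\sup_{j,x}m_j(x)c_j(x)$ is finite.

If $x-R_0\le4r_j$, then $m_jc_j\lesssim1$. Otherwise we have $m_j(x)\le2^{(j-i+1)/2}m_i(x-2r_j)$ for $i\le j$. Use this for $i\ge J$, and use $m_j\lesssim2^{j/2}$ for the other terms. We obtain $X\le C_J+C\beta_JX$. For large $J$ this bounds $X$ independently of $\Lambda$. Hence $\|\one_{v\ge R_0+1}\Theta\|_j\lesssim r_j^{1/2}$.

Now let $r\le1$. By \eqref{dya}, $|\Theta|\lesssim r\log(2/r)$ for $u\ge R_0+1$. By \eqref{K1}, it follows that $|\Theta|\lesssim r$ for $u\ge R_0+3$. Thus $|\Psi|\lesssim r$ on $\Delta_L\cap\{v\ge u_0\}$.

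\smallskip
\emph{The region $u\le u_1$, for fixed $u_1$.} Points with $u\le-R_1$ only see sources with $s\ge R_1$. By \eqref{K1} and \eqref{cN}, the supremum $m$ of $|\Psi|$ over such points in $\Delta_L$ satisfies $m\le C+CR_1^{-2}(m+m^3)$. For large $R_1$, continuity in the size of the triangle gives $m\lesssim1$.

Now let $-R_1\le u\le u_1$. The sources with $u'\le-R_1$ contribute $O(1)$. So do those with $s\le1$, by \eqref{dya}, since they lie in a fixed triangle. The remaining sources satisfy $|\cN|\lesssim s^{-2}|\Psi|$. Gronwall's inequality in $u$ now bounds $\Psi$ on $\{u\le u_1\}$, with a constant depending on $u_1$.

\smallskip
\emph{The region $u\ge u_0$.} By the previous steps, $|\cN|\lesssim\jp s^{-4}$ on each set $\{v'\ge u_0,\ u'\le u_1\}$. Hence $\Psi$ is Lipschitz for $u_0\le u\le u_1$. By \eqref{K2}, $\Psi_t+\Psi_r=O(\jp r^{-2})$ on the cone $u=u_0$. By \eqref{fr}, the energy flux
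\[
\int_{u=u_0}\Bigl(\frac w2(f_t+f_r)^2+\sin^2f+\frac{\sin^4f}{2r^2}\Bigr)dr
\]
is therefore bounded. There is no flux through the axis. Indeed $w^{1/2}f_r$ is locally bounded, and $\Psi_t(\cdot,r)\to0$ in $L^1_{loc}$ as $r\to0$. So the part of the energy \eqref{en} in $r\le t-u_0$ is bounded uniformly in $t$.

Integrating $f_r$ inward from the cone gives $|f|\lesssim r^{-1/2}$. Integrating $|\sin f|\,f_r$ outward from the axis gives $|\Theta^0|\lesssim r^{1/2}$. Together these yield $|\Psi|\lesssim r^{1/2}$ for $v\ge u_0$. We now apply \eqref{cN} and \eqref{K1} twice. The first application gives $|\Psi|\lesssim\min(r^{3/4},1)$, and the second gives $|\Psi|\lesssim\min(r,1)$.

\smallskip
\emph{Convergence.} Let $\Psi_k$ be solutions with profiles in $\mathcal B$, and let $t_k\to\infty$. The translates $\Psi_k(\cdot+t_k,\cdot)$ are eventually uniformly Lipschitz on compact sets. By \eqref{freedec} and dominated convergence, every limit point satisfies the hypotheses of Proposition \ref{liou}. So every limit point is zero.
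\end{proof}

By Proposition \ref{unif} and \eqref{K2}, for $t\ge0$ and $r\ge1$,
\begin{equation}\label{rad}
\Psi=F(u)+\frac{h(u)}r+O(r^{-2}),\qquad h=h_{\cN(\Psi)}-\int_u^\infty H,\qquad F=h' .
\end{equation}
Both $h$ and $F$ are bounded. Since $rf-\Psi\to0$ as $r\to\infty$, the function $F$ is the radiation field of Theorem \ref{T2}.

\section{The late-time tail}
For $u>0$ write $K=K_*+K^*$. Here $K_*$ integrates over $u'>u/2$, and $K^*$ over $u'<u/2$. In the second region $s\ge v'/4$. Hence, for sources supported in $\tau\ge0$ and for $k\ge4$,
\begin{equation}\label{far}
\bigl|K^*[\varphi(u')s^{-k}]\bigr|\lesssim\|\varphi\|_{L^1}\,rv^{-1}u^{1-k},\qquad\bigl|K^*[s^{-k}]\bigr|\lesssim rv^{-1}u^{2-k}.
\end{equation}
The same bounds hold for any source dominated by one of these.

For two solutions $\Psi$ and $\tilde\Psi$ with profiles in $\mathcal B$, put
\begin{equation}\label{p}
p=\int_0^1\cN_\psi\bigl(r,\theta\Psi+(1-\theta)\tilde\Psi\bigr)d\theta .
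\end{equation}
If $\tilde\Psi=0$, then $p\Psi=\cN(\Psi)$. If both solutions vanish, then $p=P_Q$. By Proposition \ref{unif}, $p\lesssim p_0$ for $v\ge u_0$. Also $p\to P_Q$ as $t\to\infty$, locally uniformly in $r>0$ and uniformly over $\mathcal B$.

\begin{lem}\label{renew}
Let $\gamma\ge0$. There are constants $U_0$ and $C$ with the following property. Let $U\ge U_0$, and let $p$ be as in \eqref{p}. Let $D$ be continuous for $u\ge U/2$, and suppose that
\[
z(u)=\sup_{r>0}\frac{|D(u+r,r)|}{r\jp r}
\]
is bounded. Assume that $z(u)\le Bu^{-\gamma}$ for $U/2\le u\le U$, and that
\[
|D-K_*[pD]|\le B\,r\jp r\,u^{-\gamma}\qquad\text{for }u\ge U .
\]
Then $z(u)\le CBu^{-\gamma}$ for all $u\ge U$.
\end{lem}

\begin{proof}
It suffices to bound the finite quantity $\sup\varpi z$, where $\varpi(u)=\min(u,\Lambda)^\gamma$, uniformly in $\Lambda\ge1$. If this fails, there are $U_k\to\infty$, $\varpi_k$, $p_k$ and $D_k$ with $\sup\varpi_kz_k=1$ and $B_k\to0$. Choose $u_k>U_k$ with $\varpi_k(u_k)z_k(u_k)\ge\frac12$. Set
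\[
\tilde D_k(t,r)=\varpi_k(u_k)D_k(t+u_k,r),\qquad G_k=\one_{u>-u_k/2}\;p_k(t+u_k,r)\,\tilde D_k .
\]
Then $|G_k|\lesssim p_0\,r\jp r=\jp r^{-2}$. We claim that, uniformly for $r>0$ and bounded $u$,
\begin{equation}\label{close}
\frac{\tilde D_k-KG_k}{r\jp r}\to0 .
\end{equation}
Where $u+u_k\ge U_k$, this follows from the hypothesis, because the two cut-offs in $u'$ differ only where $s\gtrsim u_k$. Where $u+u_k<U_k$, both terms are $O(B_kr\jp r)$.

By \eqref{K1}, the functions $KG_k$ are uniformly Lipschitz and $O(r)$. So a subsequence of $\tilde D_k$ converges locally uniformly to a solution of $D=K[P_QD]$ with $|D|\lesssim r$. By \eqref{K1} again, $|D|\lesssim\min(r,1)$. Proposition \ref{liou} gives $D=0$. Hence $G_k\to0$ locally uniformly in $r>0$.

On the cone $u=0$, the ratio $|KG_k|/(r\jp r)$ is $O(1/r)$. It is also at most
\[
\int_0^\infty\sup_{|\tau|\le s+2r}|G_k(\tau,s)|\,ds,
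\]
which tends to zero for bounded $r$. So the ratio tends to zero uniformly in $r$. Together with \eqref{close}, this contradicts the choice of $u_k$.
\end{proof}

\begin{lem}\label{weak}
For $u\ge u_0$ we have $|\Psi|\lesssim\min(ru^{-3},u^{-2})$. Moreover $|F(u)|\lesssim\jp u^{-2}$ for all $u\in\R$.
\end{lem}

\begin{proof}
By \eqref{p0}, \eqref{freedec} and \eqref{far}, $|\Psi-K_*[\cN(\Psi)]|\lesssim rv^{-1}u^{-2}$. Lemma \ref{renew} with $\gamma=3$ gives $|\Psi|\lesssim r\jp ru^{-3}$.

Combine this with $|\Psi|\lesssim\min(r,1)$. For $u'>u/2$ and large $u$ we get
\[
|\cN(\Psi)|\lesssim\min\bigl(\jp s^{-2}u^{-3},\ \jp s^{-8/3}u^{-2}\bigr).
\]
The bound on $\Psi$ now follows from \eqref{K1}. It implies the bound on $F$ for $u\ge u_0$.

For $u\le-R_0$, all sources satisfy $s\ge|u|$. So $|F(u)|\lesssim|H(u)|+\int_{|u|}^\infty s^{-3}ds\lesssim u^{-2}$.
\end{proof}

\begin{proof}[Proof of \eqref{tail}]
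Put
\[
\cT(t,r)=\frac t{(t^2-r^2)^3},\qquad c=-\frac{64}9M,\qquad\err=r\jp r\,v^{-2}u^{-4}.
\]
For $u\ge1$, both $rv^{-1}u^{-5}$ and $\min(r,1)u^{-6}$ are $O(\err)$, and $\err\le r\jp ru^{-6}$. We shall show that
\begin{equation}\label{goal}
\Psi=c\,\zeta\,\cT+O(\err).
\end{equation}
By Proposition \ref{unif} we may assume that $u$ is large.

\smallskip
\emph{The far sources.} Integrate \eqref{expN} and insert \eqref{rad}. With $F$ and $h$ evaluated at $u'$, this gives
\[
\cN(\Psi)=\tfrac43F^3s^{-4}+4F^2(h+\alpha)s^{-5}+O\bigl(|F|s^{-6}+s^{-7}\bigr).
\]
By \eqref{far} and Lemma \ref{weak}, the remainder contributes $O(\err)$ to $K^*[\cN(\Psi)]$. So do the two main terms in the region $u'<-u/2$.

On the ray $u'=0$ we have $s=v'/2$ and $\mu=t/r-uv/(rv')$. Direct integration gives
\[
\int_u^v\mu s^{-4}dv'=-\frac{64}3r^2\,\cT(t,r),\qquad\int_u^v\mu s^{-5}dv'=-\frac{64}5\,\frac{r^2(5t^2+r^2)}{(uv)^4}=O(\err).
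\]
For $|u'|<u/2$ the same formulas hold with $t-u'$ in place of $t$. In that range $r^2|\cT(t-u',r)-\cT(t,r)|\lesssim|u'|\,\err$. Since $|F|^3\lesssim\jp{u'}^{-6}$, we conclude that
\begin{equation}\label{e1}
K^*[\cN(\Psi)]=\frac14\cdot\frac43\cdot\Bigl(-\frac{64}3\Bigr)Mr^2\cT+O(\err)=c\,r^2\cT+O(\err).
\end{equation}

\smallskip
\emph{The near sources.} By \eqref{cN} and Lemma \ref{weak}, $|\cN(\Psi)-P_Q\Psi|\lesssim\jp s^{-3}u^{-6}$ for $u'>u/2$. Hence
\begin{equation}\label{e2}
K_*[\cN(\Psi)-P_Q\Psi]=O(\err).
\end{equation}
We also claim that
\begin{equation}\label{e3}
K_*[P_Q\zeta\cT]-\cT K[P_Q\zeta]=O(\err).
\end{equation}
Note that $P_Q\zeta\lesssim\jp s^{-4}$, and that $\cT\lesssim u^{-5}$ for $u'>u/2$. If $r\ge u/8$, both terms in \eqref{e3} are $O(u^{-5})$, which suffices.

Let $r\le u/8$. The sources with $s\ge u/8$ contribute $O(ru^{-8})$. Those with $s\le u/8$ satisfy $u'>3u/4$ and $|\cT(\tau,s)-\cT(t,r)|\lesssim(r+s)u^{-6}$. Since $(r+s)\min(r,s)\le2rs$, they contribute $O(ru^{-6})$. This proves \eqref{e3}.

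\smallskip
\emph{Conclusion.} Let $D=\Psi-c\,\zeta\cT$. Using $\zeta=r^2+K[P_Q\zeta]$, \eqref{freedec} and \eqref{e1}--\eqref{e3}, we find
\[
D-K_*[P_QD]=O(\err).
\]
Lemma \ref{renew} with $\gamma=6$ gives $|D|\lesssim r\jp ru^{-6}$. By \eqref{K1} and \eqref{Qinf}, it follows that $|K_*[P_QD]|\lesssim\min(r,1)u^{-6}$. So $D=O(\err)$, which is \eqref{goal}.

Finally, $w^{1/2}\ge r$ and $|\partial_yw^{1/2}|\le\sqrt2$. Therefore
\[
\bigl|f-Q-w(r,Q)^{-1/2}\Psi\bigr|\lesssim\min\bigl(|\Psi|/r,\ \Psi^2/r^3\bigr).
\]
Use the first bound where $r^2\cT\le\err$, and the second elsewhere. In both cases the right side is $O(\err/r)$. This proves \eqref{tail}.
\end{proof}

Letting $r\to\infty$ in \eqref{goal}, we also obtain
\begin{equation}\label{F3}
|F(u)|\lesssim u^{-3}\qquad(u\ge u_0).
\end{equation}

\section{Generic non-vanishing of the tail}
Suppose that $H_k\to H$ in $\cX$. By Theorem \ref{T1}, the solutions converge locally uniformly. By \eqref{rad}, the radiation fields converge pointwise. Lemma \ref{weak} and dominated convergence then show that $M$ is continuous.

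It remains to prove density. Fix $k\in C_c^\infty((1,2))$ with $k\ge0$ and $k\not\equiv0$, and put $k_R(x)=Rk(x/R)$. For large $R$ and $0<|\ve|\le R^{-7}$, let $\tilde\Psi$ be the solution with profile $H+\ve k_R'$. Denote its radiation field by $\tilde F$ and its coefficient by $\tilde M$. These profiles stay in a bounded subset of $\cX$. The following proposition completes the proof of Theorem \ref{T2}.

\begin{prop}
If $F\equiv0$, then $\tilde F\not\equiv0$ for large $R$. In all cases, uniformly in $\ve$,
\begin{equation}\label{gen}
\lim_{R\to\infty}R^3\,\frac{\tilde M-M}\ve=48\int_1^2\frac{k(x)}{x^5}\,dx\ \Bigl(\int_\R F^2du\Bigr)^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $D=(\tilde\Psi-\Psi)/\ve$, and let $D_0$ be the free wave with profile $k_R'$. Then $D=D_0+K[pD]$, with $p$ as in \eqref{p}. By uniqueness, $D=0$ for $v\le R$. By \eqref{free}, $|D_0|\lesssim\min(r^2/R^2,1)$.

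In the region $u\le R/2$, the function $D$ is supported in $r\ge R/4$. There \eqref{K1} gives $\sup|D|\le C+CR^{-2}\sup|D|$, so $|D|\lesssim1$.

Let $X=\sup|D|/(r\jp r)$, which is finite by Proposition \ref{unif}. For $u\le R/2$ this ratio is $O(R^{-2})$. For $u\ge R/2$ we have $|K^*[pD]|\lesssim Xr/R$. Lemma \ref{renew} with $\gamma=0$ and $U=R/2$ gives $X\lesssim R^{-2}+X/R$. Hence $X\lesssim R^{-2}$. Splitting the integral in \eqref{K1} at $s=R$, we get $|K[pD]|\lesssim R^{-1}+R^{-2}\sup|D|$. Therefore, everywhere,
\begin{equation}\label{D}
D=D_0+O(R^{-1}),\qquad\dot F:=\frac{\tilde F-F}\ve=k_R'+O(R^{-1}).
\end{equation}
This proves the first assertion.

Now let $u\le R/2$. By \eqref{K2},
\[
\dot F(u)=\frac14\iint_{u'<u,\ v'>R}\frac{\tau-u}s\,pD\,du'dv' .
\]
In this region $s\ge v'/4$ and $D_0=k_R'(v')-k_R(v')/s$. By \eqref{expN} and \eqref{rad},
\[
p=4F(u')^2s^{-4}+O\bigl(|\ve|s^{-4}+|F(u')|s^{-5}+s^{-6}\bigr).
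\]
Using \eqref{D}, we obtain
\[
\dot F(u)=\iint_{u'<u,\ v'>R}F(u')^2\,\frac{\tau-u}s\,\frac{D_0}{s^4}\,du'dv'+O(R^{-4}).
\]
In particular $|\dot F(u)|\lesssim R^{-3}$ for $u\le R/2$. Substitute $v'=Rx$. For fixed $u$, dominated convergence gives
\[
R^3\dot F(u)\to\kappa\int_{-\infty}^uF^2du',\qquad\kappa=16\int_1^2\Bigl(k'-\frac{2k}x\Bigr)\frac{dx}{x^4}=32\int_1^2\frac k{x^5}\,dx .
\]

Finally,
\[
\frac{\tilde M-M}\ve=\int_\R\bigl(F^2+F\tilde F+\tilde F^2\bigr)\dot F\,du .
\]
By \eqref{F3} and \eqref{D}, the range $u\ge R/2$ contributes $O(R^{-5})$. On the remaining range we use Lemma \ref{weak} and dominated convergence. The limit in \eqref{gen} is thus
\[
3\kappa\int_\R F(u)^2\int_{-\infty}^uF(u')^2\,du'\,du=\frac{3\kappa}2\Bigl(\int_\R F^2du\Bigr)^2 .\qedhere
\]
\end{proof}

\end{document}
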